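\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{remarks}[subsubsection]{Remarks}
\numberwithin{equation}{subsection}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
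\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Shimura varieties as universal deformations]{Unitary Shimura varieties of signature $(n-1,1)$ as universal deformations of their special fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the canonical integral model of a compact unitary Shimura variety of signature $(n-1,1)$ is the universal deformation of its special fiber, regarded as a variety with no further structure. This holds for $n\geq 5$, and for $n=4$ if the model is smooth, at odd primes unramified in the totally real field. The level at $p$ may be hyperspecial, or self-dual or (almost) $\pi$-modular at a ramified place. The level away from $p$ is any sufficiently small one. The deformation ring is $W=W(\overline{\BF}_p)$ in the unramified case and $W[\sqrt p]$ in the ramified cases. The proof also covers compact orthogonal Shimura varieties with good reduction. We deduce:
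(1) a characterization of the canonical model by its special fiber alone;
(2) Mostow rigidity for these varieties in characteristic $p$;
(3) that all their finite \'etale correspondences lift to characteristic zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
An integral model of a Shimura variety is usually singled out in one of two ways. The first is to write down a moduli problem. For unitary groups at ramified primes this is delicate, because the functor of Rapoport and Zink \cite{RZ} need not be flat. In signature $(n-1,1)$ the correct functor is known at every parahoric level by a theorem of Luo \cite{Luo24}, which completes work of Pappas, Rapoport, Smithling, Zhang and others \cite{Pa00,PR09,Sm15,RSZ17}. For recent progress on other signatures and other groups, see \cite{Luo26,YZZ26}. The second way is to start from the generic fiber and ask that additional structure extend, such as the tower of covers, a shtuka, or a related $p$-adic object \cite{Ki10,PR24,MY26}.

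Both descriptions refer to data beyond the underlying scheme. In this paper we ask whether any such data are needed. \emph{Does the special fiber, as an abstract variety, determine the integral model?}

The corresponding question over $\BC$ has a classical answer. A compact ball quotient of dimension at least two has no deformations, by Calabi and Vesentini \cite{CV60}, and its fundamental group determines it up to isometry, by Mostow \cite{Mo73}. Rigidity is also one reason why such varieties are defined over number fields \cite{Fa84}. We prove a counterpart in mixed characteristic. The special fiber deforms in exactly one direction, the arithmetic one, and the resulting family is the canonical model. Even the ramification of the base ring can be read off from the special fiber.

\subsection{The main theorem}\label{intro_main}
Let $p$ be an odd prime, and put $k=\overline{\BF}_p$ and $W=W(k)$. We fix an isomorphism of $\BC$ with an algebraic closure of $W[1/p]$.

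Let $F/F_0$ be a CM extension such that $F_0\neq\BQ$ and $p$ is unramified in $F_0$. Let $(V,h)$ be an $F/F_0$-hermitian space of dimension $n\geq 4$, of signature $(n-1,1)$ at one real embedding $\psi_0$ and positive definite at the others. Through the fixed isomorphism, $\psi_0$ determines a place $v\mid p$ of $F_0$. Let $\Lambda\subset V\otimes\BQ_p$ be an $\CO_F\otimes\BZ_p$-lattice which is self-dual at the places other than $v$. If $v$ ramifies in $F$, let $\Pi$ be a uniformizer of $F_v$ with $\overline\Pi=-\Pi$. We consider the following three cases, and define $\CO$ by the last column.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|l|l|c|}
\hline
Case & Hypothesis & Special fiber & $\CO$\\
\hline
(U) & $p$ unramified in $F$; $\Lambda_v^\vee=\Lambda_v$ & smooth & $W$\\
\hline
(R0) & $v$ ramified; $\Lambda_v^\vee=\Lambda_v$; $n\geq 5$ & isolated singularities & $W[\sqrt p]$\\
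\hline
(R1) & $v$ ramified; $\Pi\Lambda_v\subset^{\leq 1}\Lambda_v^\vee\subset\Lambda_v$ & smooth & $W[\sqrt p]$\\
\hline
\end{tabular}
\end{center}
\medskip

Here $\subset^{\leq1}$ denotes an inclusion of colength at most one. Thus (R1) is the $\pi$-modular case for even $n$ and the almost $\pi$-modular case for odd $n$. These are the unitary cases of exotic good reduction \cite{HPR}.

For a sufficiently small level $K^p$ away from $p$, let $\CM$ be the canonical model over $\CO$, that is, the flat closure of the generic fiber in the Rapoport--Zink moduli scheme (\S\ref{shim_model}). For a proper $k$-scheme $X$, let $\Def_X$ be the functor of flat deformations of $X$ over artinian local $W$-algebras with residue field $k$.

\begin{theorem}\label{main}
Assume \textup{(U)}, \textup{(R0)} or \textup{(R1)}. Let $\CX$ be a connected component of $\CM$, or more generally any connected scheme finite \'etale over $\CM$, and let $X$ be its special fiber. Then $\Def_X$ is pro-represented by $\CO$, and the formal completion of $\CX$ is the universal deformation.
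\end{theorem}

No polarization, abelian scheme or group action on $X$ is required to deform. The same proof applies to orthogonal groups.

\begin{theorem}\label{main_orth}
Consider a quadratic space over $F_0$ of signature $(d,2)$ at $\psi_0$, with $d\geq 3$, which is positive definite at the other real places and has a self-dual lattice at $p$. Let $\CX$ be a connected scheme finite \'etale over the associated smooth integral model over $W$ \textup{(\S\ref{shim_orth})}, and let $X$ be its special fiber. Then $\Def_X$ is pro-represented by $W$, and the formal completion of $\CX$ is the universal deformation.
\end{theorem}

In the next two statements, $\CX$ and $\CX'$ are as in either theorem. They may come from unrelated data. In the orthogonal case we put $\CO=W$.

\begin{corollary}\label{cor_lift}
Let $A$ be a complete noetherian local ring with residue field $k$, and let $\CY$ be a proper flat $A$-scheme with special fiber $X$. There are a unique $W$-algebra homomorphism $\CO\to A$ and a unique isomorphism $\CY\simeq\CX\otimes_\CO A$ which is the identity on $X$. In particular, in the ramified cases the lifts of $X$ to $A$ correspond to the square roots of $p$ in $A$, and $X$ does not lift to $W/p^2$.
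\end{corollary}

\begin{corollary}[Mostow rigidity in characteristic $p$]\label{cor_mostow}
Reduction is a bijection from the finite \'etale $W$-morphisms $\CX\to\CX'$ to the finite \'etale $k$-morphisms $X\to X'$. In particular:
\begin{enumerate}
\item every isomorphism $X\simeq X'$ lifts uniquely to an isomorphism $\CX\simeq\CX'$ of $W$-schemes;
\item every finite \'etale correspondence between $X$ and $X'$ lifts to one between $\CX$ and $\CX'$;
\item if $\CX$ and $\CX'$ are in case \textup{(U)} and $X\simeq X'$, then the lattices uniformizing $\CX_\BC$ and $\CX'_\BC$ are conjugate in $\mathrm{PU}(n-1,1)$.
\end{enumerate}
\end{corollary}

\begin{remarks}\leavevmode
\begin{enumerate}
\item In case (U) and in the orthogonal case, the theorems amount to the vanishing of $H^1(X,T_X)$. For one fixed Shimura variety, this follows from \cite{CV60} by semicontinuity outside a finite set of primes. That set depends on the level, and the argument does not identify it. Here $p$ is prescribed, and the statement holds throughout the prime-to-$p$ tower. The closest results we know are the vanishing theorems of Lan and Suh \cite{LS12} for automorphic bundles modulo $p$. They use a lift to $W/p^2$ and assume $p$ large compared with the dimension and the weight.
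\item At ramified primes the Calabi--Vesentini theorem fails on the special fiber. For example, $\dim H^1(X,T_X)=1$ in case (R1). Theorem \ref{main} says that the canonical model accounts for all of this failure.
\item Shimura curves of genus at least two are not rigid, so in dimension one the canonical lift has to be selected by extra structure; compare \cite{Moc96}.
\item We do not treat $p=2$, dimension two, non-compact varieties or other signatures. Nor do we treat levels at which the special fiber of the local model is reducible, such as the strongly non-special levels of \cite{Luo24}.
\end{enumerate}
\end{remarks}

\subsection{The method}
Let $(R,\fm)$ be the deformation ring of $X$. The usual tangent space only measures $\fm/(\fm^2,p)$. We bound all of $\fm/\fm^2$ by
\[
\dim_k\fm/\fm^2\leq\dim_k H^1(U,\sF^*T_U),
\]
where $U\subset X$ is a smooth open subset with finite complement and $\sF$ is Frobenius. This is a consequence of the theorem of Deligne and Illusie \cite{DI87}. The idea that $H^1(\sF^*T)$ is the home of an arithmetic Kodaira--Spencer class goes back to their work and to Buium \cite{Bu95}; see also \cite{DKRZ}.

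The main step is to show that the right side is at most $1$. In all our cases, de Rham cohomology provides a vector bundle on $U$ with two three-step filtrations, whose outer graded pieces are powers of one ample line bundle. It is a version of an $F$-zip \cite{MW04} with the Hodge numbers $(1,*,1)$ of a K3 surface. Comparing the two filtrations lets us remove a Frobenius twist from a tensor factor without losing negativity. This gives a Serre vanishing theorem which is uniform in all Frobenius twists. We then descend along Frobenius, as in the arguments of Szpiro and Raynaud \cite{Sz79,DI87}. No lifting of $X$ is used in this step.

It follows that $R$ is a discrete valuation ring between $W$ and $\CO$. In the ramified cases we exclude $R=W$ using the geometry of the local model.

\subsection{Outline}
Section \ref{def} proves the bound for $\fm/\fm^2$, and Section \ref{van} proves the vanishing theorem. Neither involves Shimura varieties. Section \ref{lm} describes the ramified local models away from the worst point. Section \ref{shim} proves the two theorems, and Section \ref{app} proves the corollaries.

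\section{Deformations and the Frobenius twist of the tangent bundle}\label{def}
In this section $U$ is a smooth connected $k$-variety with absolute Frobenius $\sF$. We write $T$ and $\Omega^j$ for $T_U$ and $\Omega^j_U$. We also write $H^i(\CV)$ for $H^i(U,\CV)$, and $h^i(\CV)$ for its dimension, which may be infinite. If $t=p^a$, then $\CV^{(t)}$ denotes the pullback of $\CV$ by $\sF^a$.

\subsection{Injectivity of Frobenius}
Pullback gives $p$-linear maps $H^i(\CV)\to H^i(\CV^{(p)})$. Since $k$ is perfect, injectivity of such a map implies $h^i(\CV)\leq h^i(\CV^{(p)})$.

\begin{lemma}\label{inj}
Let $\CV$ be a vector bundle on $U$. The map $H^i(\CV)\to H^i(\CV^{(p)})$ is injective in each of the following cases:
\begin{enumerate}
\item $i=0$;
\item $i=1$ and $H^0(\Omega^1\otimes\CV^{(p)})=0$;
\item $i=2$ and $H^0(\Omega^1\otimes\CV)=H^1(\Omega^1\otimes\CV^{(p)})=H^0(\Omega^2\otimes\CV^{(p)})=0$.
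\end{enumerate}
\end{lemma}
\begin{proof}
Let $B^j\subset Z^j\subset\sF_*\Omega^j$ be the sheaves of exact and closed forms. The de Rham differential and the Cartier operator give exact sequences
\[
0\to\CO_U\to\sF_*\CO_U\to B^1\to0,\qquad
0\to B^1\to Z^1\to\Omega^1\to0,\qquad
0\to Z^1\to\sF_*\Omega^1\to B^2\to0.
\]
Tensor them with $\CV$, and note that $\CV\otimes\sF_*\Omega^j=\sF_*(\CV^{(p)}\otimes\Omega^j)$. By the first sequence, the kernel of our map is a quotient of $H^{i-1}(\CV\otimes B^1)$. This proves (i) and (ii). In case (iii), the third sequence gives $H^1(\CV\otimes Z^1)=0$, and then the second gives $H^1(\CV\otimes B^1)=0$.
\end{proof}

\subsection{The embedding dimension of the deformation ring}

\begin{proposition}\label{embdim}
Let $X$ be a normal connected proper $k$-variety, and let $U\subset X$ be a smooth open subset whose complement has codimension at least two. Suppose that
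\[
H^0(U,T)=0\quad\text{and}\quad H^0(U,\Omega^1\otimes T^{(p)})=0.
\]
Then deformations of $X$ have no nontrivial automorphisms, $\Def_X$ is pro-represented by a complete noetherian local $W$-algebra $(R,\fm)$, and $\dim_k\fm/\fm^2\leq h^1(T^{(p)})$.
\end{proposition}
\begin{proof}
A derivation of $\CO_X$ is determined by its restriction to $U$, so there are no nonzero global derivations. By induction on the length of the base, deformations of $X$ have no nontrivial automorphisms. Hence $\Def_X$ is pro-representable \cite[Theorem 2.11 and Proposition 3.10]{Sch68}.

Let $j:U\to X$ be the inclusion. If $X'$ is a deformation of $X$ over $k[\varepsilon]$, then $\CO_{X'}$ is an extension of $\CO_X$ by $\CO_X$. Since $\CO_X=j_*\CO_U$, it follows that $\CO_{X'}=j_*(\CO_{X'}|_U)$. Thus restriction embeds $\Def_X(k[\varepsilon])$ in $H^1(T)$, and
\begin{equation}\label{tangent}
\dim_k\fm/(\fm^2,p)\leq h^1(T).
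\end{equation}

Let $H$ be the first hypercohomology group of $T\otimes\sF_*\Omega^\bullet$. It is the first de Rham cohomology group of $T^{(p)}$ with its canonical connection. Since $H^0(\Omega^1\otimes T^{(p)})=0$, the natural map $H\to H^1(T^{(p)})$ is injective. On the other hand, the Cartier isomorphism gives an exact sequence
\[
0\to H^1(T)\to H\to H^0(T\otimes\Omega^1).
\]
If $p\in\fm^2$, the proposition now follows from \eqref{tangent}.

Suppose that $p\notin\fm^2$. Dividing $R/\fm^2$ by a complement to $p$ in $\fm/\fm^2$, we obtain a homomorphism $R\to W/p^2$. So $U$ lifts to $W/p^2$. By \cite[Th\'eor\`eme 2.1]{DI87}, the complex $\tau_{\leq1}\sF_*\Omega^\bullet$ is then isomorphic to $\CO_U\oplus\Omega^1[-1]$ in the derived category. Hence $H\to H^0(T\otimes\Omega^1)$ is surjective. The target contains the identity of $T$, so
\[
\dim_k\fm/\fm^2\leq h^1(T)+1\leq\dim_kH\leq h^1(T^{(p)}).\qedhere
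\]
\end{proof}

\section{A vanishing theorem}\label{van}
We keep the notation of Section \ref{def}. Recall that $p\geq3$.

\subsection{The hypotheses}
By a \emph{monad} we mean a complex of vector bundles in degrees $-1,0,1$ whose first map is the inclusion of a subbundle and whose second map is surjective. Its cohomology is a vector bundle in degree $0$. Duals and Frobenius twists of monads are monads.

\begin{definition}\label{zip}
Let $q=p^f$ with $f\geq1$. A \emph{$q$-zip of K3 type} on $U$ consists of a line bundle $\CL$, vector bundles $\CE$ and $\CS$, and two monads
\begin{align}
\CL\to\CE\to\CL^{-1}&\qquad\text{with cohomology }\CS,\label{hodge}\\
\CL^{-q}\to\CE\to\CL^{q}&\qquad\text{with cohomology }\CS^{(q)}.\label{conj}
\end{align}
Its \emph{Hasse invariant} $\Ha$ is the composite $\CL\to\CE\to\CL^q$.
\end{definition}

The dual monads make $(\CL,\CE^\vee,\CS^\vee)$ a $q$-zip of K3 type as well. Put
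\[
\CN=\CL^{-1}\otimes\CS,\qquad \CN'=\CL^{-1}\otimes\CS^\vee.
\]
We impose two conditions.
\begin{itemize}[leftmargin=2.5em]
\item[\texttt{Z1.}] We have $H^0(\CO_U)=k$. For every finite, possibly empty, tensor product $\CV$ of bundles of the form $\CE^{(t)}$ and $(\CE^\vee)^{(t)}$, we have $H^i(\CV\otimes\CL^{-e})=0$ for $i\leq2$ and $e\gg0$.
\item[\texttt{Z2.}] One of the following holds:
\begin{itemize}
\item[(a)] $T$ is a direct summand of $\CN$;
\item[(b)] $T$ is an extension, in either order, of $\CN$ and $\CL^{-2}$, and if $q=3$ then $\Ha\neq0$.
\end{itemize}
\end{itemize}

\begin{theorem}\label{vanishing}
Suppose that $U$ carries a $q$-zip of K3 type satisfying \textup{\texttt{Z1}} and \textup{\texttt{Z2}}. Then
\[
H^0(T)=0,\qquad H^0(\Omega^1\otimes T^{(p)})=0,\qquad h^1(T^{(p)})\leq1.
\]
\end{theorem}

The proof occupies the rest of this section. We often omit tensor signs.

\subsection{Uniform vanishing}
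A \emph{word of depth $e\in\BZ$ and length $r\geq 0$} is an expression
\[
\CW=\CL^{-e}\,\CN_1^{(t_1)}\cdots\CN_r^{(t_r)},
\]
where each $\CN_a$ is $\CN$ or $\CN'$ and each $t_a\geq1$ is a power of $p$. Then $\CW^{(p)}$ is a word of depth $pe$ and length $r$.

By \texttt{Z2}, the bundle $\Omega^1$ is either a summand of $\CL^2\CN'$ or an extension of $\CL^2\CN'$ and $\CL^2$. Hence:
\begin{equation}\label{omega}
\parbox{0.8\textwidth}{$\Omega^1\otimes\CW$ is obtained by extensions and direct summands from words of depth $e-2$ and length at most $r+1$.}
\end{equation}
The next lemma is the step that removes a Frobenius twist.

\begin{lemma}\label{reduce}
For every vector bundle $\CB$, every power $t\geq 1$ of $p$ and every $i$, we have
\begin{align*}
h^i(\CB\,\CN^{(qt)})\leq{}& h^{i-1}(\CB)+h^{i+1}(\CB\,\CL^{-2qt})\\
&+h^i(\CB\,\CL^{-(q-1)t})+h^i(\CB\,\CL^{-(q-1)t}\CN^{(t)})+h^i(\CB\,\CL^{-(q+1)t}).
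\end{align*}
The same holds with $\CN'$ in place of $\CN$.
\end{lemma}
\begin{proof}
By \eqref{conj}, the bundle $\CN^{(q)}$ is the cohomology of a monad
\begin{equation}\label{conj2}
\CL^{-2q}\to\CL^{-q}\CE\to\CO_U.
\end{equation}
By \eqref{hodge}, the middle term has a filtration with graded pieces $\CL^{1-q}$, $\CL^{1-q}\CN$ and $\CL^{-1-q}$. Apply $(-)^{(t)}$, tensor with $\CB$, and take hypercohomology. For $\CN'$, use the dual zip.
\end{proof}

\begin{lemma}\label{uniform}
There is an integer $e_0$ such that $H^i(\CW)=0$ for every word $\CW$ of depth at least $e_0$ and length $r$, whenever $i+r\leq2$.
\end{lemma}
\begin{proof}
First suppose that all $t_a<q$. There are finitely many choices of $r\leq2$, the $\CN_a$ and the $t_a$. For each choice, a tensor product of twists of \eqref{hodge} and its dual represents $\CW$ by a complex in degrees $[-r,r]$. Its terms are sums of bundles $\CV\otimes\CL^{c-e}$, with $\CV$ as in \texttt{Z1} and with $\CV$ and $c$ independent of $e$. Only cohomology groups of these terms in degrees at most $i+r\leq2$ contribute to $H^i(\CW)$. So \texttt{Z1} provides an $e_0$ which works for all such words.

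The same $e_0$ works in general, by induction on $\sum_at_a$. If some $t_a\geq q$, write $t_a=qt$ and $\CW=\CB\,\CN_a^{(qt)}$, and apply Lemma \ref{reduce}. Each word on the right side has depth at least $e$ and a smaller value of $\sum_a t_a$. In each term, the cohomological degree plus the length is at most $i+r$. Hence all five terms vanish.
\end{proof}

\subsection{Descent to small depth}

\begin{proposition}\label{positive}
Let $\CW$ be a word of depth $e\geq1$ and length $r$.
\begin{enumerate}
\item If $r\leq2$, then $H^0(\CW)=0$.
\item If $r\leq1$, then $H^1(\CW)=0$.
\item If $r=0$ and $e\geq3$, then $H^2(\CW)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
In each part the hypotheses pass from $\CW$ to $\CW^{(p)}$, and the conclusion holds for $\CW^{(p^a)}$ with $a\gg0$ by Lemma \ref{uniform}. So it is enough to verify the corresponding condition in Lemma \ref{inj}.

For (i) there is nothing to verify. For (ii), we have $H^0(\Omega^1\otimes\CW^{(p)})=0$ by \eqref{omega} and (i), because $pe-2\geq1$.

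For (iii), we have $H^0(\Omega^1\otimes\CW)=0$ by (i), because $e-2\geq1$. Next, $H^1(\Omega^1\otimes\CW^{(p)})=0$ by (ii). Finally $\Omega^2$ embeds in $\Omega^1\otimes\Omega^1$, so $H^0(\Omega^2\otimes\CW^{(p)})=0$ by (i), because $pe-4\geq1$.
\end{proof}

\begin{proposition}\label{border}\leavevmode
\begin{enumerate}
\item A word of depth $0$ and length $1$ or $2$ has no nonzero sections.
\item If $s$ is a power of $p$ with $p\leq s\leq q$, then $H^0(\Omega^1\otimes\CN^{(s)})=0$.
\item We have $h^1(\CN^{(q)})\leq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By Lemma \ref{inj}(i), we may assume that the word has the form $\CB\,\CN_1^{(qt)}$, where $\CB$ has depth $0$ and length at most $1$. Apply Lemma \ref{reduce} with $i=0$. The term $h^{-1}(\CB)$ is zero, and the other four vanish by Proposition \ref{positive}.

(ii) Put $u=q/s$, so that $u\leq q/3$. After applying $(-)^{(u)}$, it suffices to show that $H^0(\CB\,\CN^{(q)})=0$ for
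\[
\CB=\CL^{2u}(\CN')^{(u)},\qquad\text{and in case \texttt{Z2}(b) also for}\quad\CB=\CL^{2u}.
\]
Apply Lemma \ref{reduce} with $i=0$ and $t=1$. Apart from $h^{-1}(\CB)=0$, the terms involve words of depths
\[
2q-2u,\qquad q-1-2u,\qquad q-1-2u,\qquad q+1-2u.
\]
If $q>3$, all these numbers are positive, and we conclude by Proposition \ref{positive}.

Let $q=3$, so that $u=1$. For $\CB=\CL^2\CN'$, the two words of depth $0$ are $\CN'$ and $\CN'\CN$, which have no sections by (i). For $\CB=\CL^2$, we use \eqref{conj2} to write $\CL^2\CN^{(3)}$ as the cohomology of
\[
\CL^{-4}\to\CL^{-1}\CE\to\CL^2.
\]
As $H^1(\CL^{-4})=0$, every section lifts to a section of $\CL^{-1}\CE$ which maps to zero in $\CL^2$. The graded pieces of $\CL^{-1}\CE$ are $\CO_U$, $\CN$ and $\CL^{-2}$. By (i) and Proposition \ref{positive}, its sections are therefore the scalar multiples of the inclusion $\CL\to\CE$. This inclusion maps to $\Ha$, which is nonzero by \texttt{Z2}(b). So the lift is zero.

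(iii) Apply Lemma \ref{reduce} with $\CB=\CO_U$, $t=1$ and $i=1$. The first term is $h^0(\CO_U)=1$. The others vanish by Proposition \ref{positive}, since $2q\geq3$ and $q-1\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Propositions \ref{positive} and \ref{border} show that none of
\[
\CN,\qquad\CL^{-2},\qquad\Omega^1\otimes\CN^{(p)},\qquad\Omega^1\otimes\CL^{-2p}
\]
has a nonzero section. By \texttt{Z2}, this gives the first two assertions. Since $H^1(\CL^{-2p})=0$, we also have $h^1(T^{(p)})\leq h^1(\CN^{(p)})$. Finally, Lemma \ref{inj}(ii) and Proposition \ref{border}(ii), (iii) give
\[
h^1(\CN^{(p)})\leq\cdots\leq h^1(\CN^{(q)})\leq1.\qedhere
\]
\end{proof}

\section{The ramified local models}\label{lm}
In this section we are in case (R0) or (R1). We describe the special fiber of the local model in a form from which its tangent bundle can be read off.

\subsection{Recollections}\label{lm_recall}
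Let $L=\Lambda\otimes_{\CO_{F_0}\otimes\BZ_p,\psi_0}W$. It is free of rank $n$ over $W[\Pi]$. We write $\pi\in\CO$ for the image of $\Pi$ under an extension of $\psi_0$. Put $b=h$ in case (R0) and $b=\Pi h$ in case (R1). This form takes values in $W[\Pi]$ on $L$, and we take it to be conjugate-linear in the first variable. Let $b_0$ be its reduction to $E=L/\Pi L$.

In case (R0), the form $b_0$ is symmetric and perfect. In case (R1) it is alternating, and its radical has dimension $0$ or $1$ according as $n$ is even or odd.

The local model $M^\loc$ is a flat projective $\CO$-scheme of relative dimension $n-1$. It classifies certain $\Pi$-stable subbundles $\CF$ of rank $n$ of $L\otimes_W\CO_S$, for $\CO$-schemes $S$; see \cite[\S2]{Luo24} for the functor. We have $b(\CF,\CF)=0$, since this holds on the generic fiber. On the special fiber $M$ we have $\bigwedge^2(\Pi\mid\CF)=0$. The subspace $\CF=\Pi(L\otimes k)$ is called the \emph{worst point}. We need the following known facts.

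\begin{itemize}[leftmargin=2.5em]
\item[\texttt{M1.}] In case (R0), $M^\loc$ is smooth away from the worst point. For an orthonormal basis of $L$, the standard chart around the worst point is
\[
\Spec\frac{\CO[\bA]}{\bigl(\bigwedge^2\bA,\ \bA-\bA^t,\ \tr(\bA)-2\pi\bigr)},
\]
where $\bA$ is an $n\times n$ matrix. On the special fiber, $\bA$ is the matrix of the projection $\CF\to E$. See \cite[Theorem 4.5 and its proof]{Pa00}, and compare \cite[\S8]{Luo24}.
\item[\texttt{M2.}] In case (R1) with $n$ even, $M^\loc$ is smooth and does not contain the worst point \cite[\S5.3 and Remark 7.4]{PR09}.
\item[\texttt{M3.}] In case (R1) with $n$ odd, $M^\loc$ is smooth, by a result of Richarz \cite[Proposition 4.16]{Ar09}. The standard chart of $M$ around the worst point meets every orbit of the parahoric group. It is the affine space of row vectors $x$ of length $n-1$, and on it the projection $\CF\to E$ has matrix
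\[
\begin{pmatrix}-\tfrac12Jx^tx&0\\ x&0\end{pmatrix}.
\]
Here $J$ is invertible, and the last basis vector of $E$ spans the radical \cite[\S\S3.1, 4.1, 4.3]{Luo24}.
\end{itemize}

The $2$-minors of a symmetric matrix define the second Veronese ring. So the substitution $\bA=(z_iz_j)$ identifies the chart in \texttt{M1} with
\begin{equation}\label{cone}
\Spec\Bigl(\CO[z_1,\dots,z_n]\big/\bigl(\textstyle\sum_iz_i^2-2\pi\bigr)\Bigr)\big/\{\pm1\}.
\end{equation}
In particular, $M$ is normal and Cohen--Macaulay in all cases.

\subsection{The complement of the worst point}
Let $M^\circ\subset M$ be the complement of the worst point. On $M^\circ$, let $\CL$ be the image of $\CF$ in $E$. Multiplication by $\Pi$ identifies $E$ with $\Pi(L\otimes k)$, and we put $\CP=\{y\in E:\Pi y\in\CF\}$.

\begin{proposition}\label{lm_open}
The sheaves $\CL\subset\CP$ are subbundles of ranks $1$ and $n-1$, and $b_0$ identifies $E/\CP$ with $\CL^{-1}$. Moreover:
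\begin{enumerate}
\item In case \textup{(R1)}, the morphism $M^\circ\to\BP(E)$ given by $\CL$ is an open immersion.
\item In case \textup{(R0)}, it makes $M^\circ$ an open subscheme of a torsor under $\Hom(\CL,E/\CP)$ over the quadric of isotropic lines in $E$.
\end{enumerate}
\end{proposition}
\begin{proof}
The projection $\CF\to E$ has the same rank as $\Pi\mid\CF$. This rank is $1$ at every point of the reduced scheme $M^\circ$. So the image $\CL$ and the kernel $\Pi\CP$ are subbundles of the stated ranks. Stability under $\Pi$ gives $\CL\subset\CP$. From $b(\CF,\Pi\CP)=0$ we get $b_0(\CL,\CP)=0$.

The line $\CL$ is nowhere contained in the radical. This needs proof only in the situation of \texttt{M3}, where it holds because $x\neq0$ implies $x^tx\neq0$. Hence $\CP=\CL^\perp$ and $E/\CP\simeq\CL^{-1}$.

Thus $\CF$ is determined by $\CL$ together with a lift $\ell$ of a generator of $\CL$, taken modulo $\Pi\CL^\perp$. Such lifts form a torsor under $\Hom(\CL,E/\CL^\perp)$. Let $N$ be the scheme of all pairs consisting of a line outside the radical and such a lift with $b(\ell,\ell)=0$. Then $M^\circ$ is a locally closed subscheme of $N$. Changing the lift gives
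\[
b(\ell+\Pi y,\ell+\Pi y)=b(\ell,\ell)+\Pi\bigl(b_0(\ell,y)-b_0(y,\ell)\bigr).
\]

In case (R1), the form $b$ is skew-hermitian, so $b(\ell,\ell)$ is a multiple of $\Pi$. The last term equals $2\Pi b_0(\ell,y)$. Hence each line has exactly one isotropic lift, and $N$ is open in $\BP(E)$.

In case (R0), the last term is zero and $b(\ell,\ell)=b_0(\ell,\ell)$. Hence $N$ is the whole torsor over the quadric.

In both cases $N$ is smooth and irreducible of dimension $n-1$. Since $M^\circ$ has the same dimension, it is open in $N$.
\end{proof}

\section{Proofs of the main theorems}\label{shim}
We now construct the zips on the special fibers and verify \texttt{Z1} and \texttt{Z2}.

\subsection{The unitary models}\label{shim_model}
Choose a totally imaginary $\xi\in F$ which generates the inverse different at the places above $p$. The alternating form $\tr_{F/\BQ}(\xi h)$ defines a PEL datum, and $\Lambda$ generates a self-dual multichain of lattices. All embeddings of $F$ take values in $\CO[1/p]$. So the moduli scheme of \cite[Definition 6.9]{RZ} is defined over $\CO$, and we let $\CM$ be the flat closure of its generic fiber.

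Let $A$ be the universal abelian scheme indexed by $\Lambda$. Let $\CH=H^1_{\mathrm{dR}}(A^\vee)$, with Hodge filtration $\CF\subset\CH$ and Gauss--Manin connection $\nabla$. The adjoint group is anisotropic over $\BQ$, so $\CM$ is proper \cite[Corollary 4.1.7]{MP19}. It is finite over a moduli space of polarized abelian varieties, so $\det\CF$ is ample \cite[Chapter IX]{MB85}.

Decompose $\CH=\bigoplus_\psi\CH_\psi$ and $\CF=\bigoplus_\psi\CF_\psi$ according to the embeddings $\psi:\CO_{F_0}\to W$. The local model is a product over $\psi$. For $\psi\neq\psi_0$ the factor is $\Spec\CO$, since its generic fiber is a point. For $\psi=\psi_0$ it is $\BP^{n-1}_W$ in case (U), and $M^\loc$ otherwise.

We use the local model diagram \cite[Chapter 3]{RZ}, \cite[Theorem 2.2]{Pa00} in the following form. \'Etale locally, $(\CM,\CF\subset\CH)$ is isomorphic to the local model with its universal subbundle. Moreover, by Grothendieck--Messing theory, the map induced by $\nabla$ identifies the tangent space of the special fiber at a closed point with the tangent space of the special fiber of the local model at the corresponding point.

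Let $\CX$ and $X$ be as in Theorem \ref{main}, and pull all these objects back to $X$. Since $\CX$ is connected and proper over $\CO$, the scheme $X$ is connected. It is normal, Cohen--Macaulay and projective of dimension $n-1$. Let $U\subset X$ be the complement of the points corresponding to the worst point. There are finitely many of these. If there are any, we are in case (R0) or in case (R1) with $n$ odd, so $\dim X\geq4$.

\subsection{Construction of the zip}
Let $q=p^f$ be the cardinality of the residue field of $v$.

\begin{proposition}\label{shim_zip}
The smooth variety $U$ carries a $q$-zip of K3 type satisfying \textup{\texttt{Z1}} and \textup{\texttt{Z2}}.
\end{proposition}
\begin{proof}
Let $\sigma$ be the Frobenius of $W$. Frobenius and Verschiebung give $\CO_F$-linear horizontal exact sequences
\begin{equation}\label{FV}
0\to(\CH_\psi/\CF_\psi)^{(p)}\xrightarrow{\Fr}\CH_{\sigma\psi}\xrightarrow{\Ver}\CF_\psi^{(p)}\to0.
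\end{equation}
If $\psi$ lies over a place unramified in $F$, put $\CE_\psi=\CH_\psi$. In this case $\CH_\psi=\CH_\varphi\oplus\CH_{\bar\varphi}$, where $\varphi$ and $\bar\varphi$ are the two extensions of $\psi$ to $F$. If $\psi$ lies over a ramified place, put $\CE_\psi=\CH_\psi/\Pi\CH_\psi$, where $\Pi$ is a uniformizer at that place. Finally put $\CE=\CE_{\psi_0}$.

\smallskip\noindent\textbf{Step 1. The embeddings $\psi\neq\psi_0$.}
In the unramified case, $\CF_\psi$ is one of the two summands of $\CH_\psi$. So on each summand either $\Fr$ or $\Ver$ is an isomorphism. In the ramified case $\CF_\psi=\Pi\CH_\psi$, and $\Fr$ maps $\CE_\psi^{(p)}$ isomorphically onto $\Pi\CH_{\sigma\psi}\simeq\CE_{\sigma\psi}$. In both cases $\CE_\psi^{(p)}\simeq\CE_{\sigma\psi}$. Composing these isomorphisms gives
\begin{equation}\label{compose}
\CE\simeq(\CE_{\sigma\psi_0})^{(q/p)}.
\end{equation}
To construct \eqref{conj}, it is therefore enough to find a monad $\CL^{-p}\to\CE_{\sigma\psi_0}\to\CL^p$ with cohomology $\CS^{(p)}$.

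\smallskip\noindent\textbf{Step 2. Case (U).}
Choose the extension $\varphi$ of $\psi_0$ for which $\CL=\CF_\varphi$ has rank one, and put $\CQ=\CH_\varphi/\CL$. The polarization gives $\CF_{\bar\varphi}\simeq\CQ^\vee$ and $\CH_{\bar\varphi}/\CF_{\bar\varphi}\simeq\CL^{-1}$. This yields \eqref{hodge} with $\CS=\CQ\oplus\CQ^\vee$. The two components of \eqref{FV} are
\[
0\to\CQ^{(p)}\to\CH_{\sigma\varphi}\to\CL^p\to0,\qquad
0\to\CL^{-p}\to\CH_{\sigma\bar\varphi}\to(\CQ^\vee)^{(p)}\to0.
\]
Together they give the second monad. Since $T\simeq\CL^{-1}\otimes\CQ$, condition \texttt{Z2}(a) holds.

\smallskip\noindent\textbf{Step 3. The ramified cases.}
The polarization gives a horizontal form $b_0$ on $\CE$. Proposition \ref{lm_open} gives subbundles $\CL\subset\CP\subset\CE$ over $U$ with $\CE/\CP\simeq\CL^{-1}$. This is \eqref{hodge} with $\CS=\CP/\CL$.

Write $\CE'=\CE_{\sigma\psi_0}$. For a local section $a$ of $\CH_{\psi_0}^{(p)}$, the section $\Fr(a)$ is divisible by $\Pi$ if and only if $\Fr(\Pi a)=0$. This holds exactly when the image of $a$ in $\CE^{(p)}$ lies in $\CP^{(p)}$. Hence $\Fr$ identifies $(\CE/\CP)^{(p)}=\CL^{-p}$ with a line subbundle $\CD\subset\CE'$.

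If $\Fr(a)=\Pi y$, the class of $y$ in $\CE'/\CD$ depends only on the image of $a$ in $\CP^{(p)}$. This class is zero if and only if $a\in\CF_{\psi_0}^{(p)}+\Pi\CH_{\psi_0}^{(p)}$, that is, if and only if the image of $a$ lies in $\CL^{(p)}$. So we obtain an injection $\CS^{(p)}\to\CE'/\CD$.

Modulo $\Pi$, Verschiebung gives a surjection $\CE'\to\CL^p$. Its kernel $\CP'$ consists of the classes $y$ with $\Ver(\Pi y)=0$. By \eqref{FV}, these are the $y$ for which $\Pi y$ lies in the image of $\Fr$. Thus $\CP'/\CD\simeq\CS^{(p)}$, and $\CD\to\CE'\to\CL^p$ is the second monad.

Consider the map $T\to\Hom(\CL,\CE/\CL)$ induced by $\nabla$. By Proposition \ref{lm_open}, it is an isomorphism in case (R1). In case (R0), it has image $\Hom(\CL,\CS)$ and kernel $\Hom(\CL,\CE/\CP)$. So we have exact sequences
\begin{align}
0\to\CN\to T\xrightarrow{\ \theta\ }\CL^{-2}\to0&\qquad\text{in case (R1)},\label{theta}\\
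0\to\CL^{-2}\to T\to\CN\to0&\qquad\text{in case (R0)}.\notag
\end{align}

Suppose that $q=3$ and $\Ha=0$. Then $\CE'=\CE$ and $\CL\subset\CP'$. The subbundle $\CP'$ is horizontal because $\Ver$ is, so it contains all derivatives of sections of $\CL$. In case (R1) these derivatives generate $\CE/\CL$, a contradiction. In case (R0) they generate $\CP/\CL$, so $\CP=\CP'$. Then $\CL=\CP^\perp$ is horizontal, which is again a contradiction. Hence \texttt{Z2}(b) holds.

\smallskip\noindent\textbf{Step 4. Condition \texttt{Z1}.}
By \eqref{FV}, each of the line bundles $\det\CH_\psi$ and $\det\CH_\varphi$ is isomorphic to its own $p^a$-th power for some $a>0$, so it is torsion. At a ramified place we have $(\det\CE_\psi)^2\simeq\det\CH_\psi$. Hence all $\det\CE_\psi$ are torsion, and by Step 1 so is $\det\CF_\psi$ for $\psi\neq\psi_0$.

Over $U$, the line bundle $\det\CF_{\psi_0}$ is $\CL\otimes\det\CQ^\vee$ in case (U) and $\CL\otimes\det\CP$ otherwise. It follows that $\CL^2$ is the restriction of a line bundle on $X$ which differs from $\det\CF$ by torsion. This line bundle is ample.

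Let $j:U\to X$ be the inclusion. We claim that every $j_*\CL^e$ is a maximal Cohen--Macaulay sheaf. If $X$ is smooth, it is a line bundle. In case (R0), consider the affine quadric cone in the special fiber of \eqref{cone}. Away from the vertex, the pullback of $\CL$ to this cone is generated by the vector $(z_1,\dots,z_n)$. So near a worst point, $j_*\CL^e$ is the even or the odd part of $k[z_1,\dots,z_n]/(\sum z_i^2)$. This proves the claim.

Let $\CV$ be any vector bundle on $X$. Either $U=X$, or $X\setminus U$ is finite and $\dim X\geq4$. By the claim and the local cohomology sequence,
\[
H^i(U,\CV\otimes\CL^{-e})=H^i(X,\CV\otimes j_*\CL^{-e})\qquad(i\leq2).
\]
The right side vanishes for $i<\dim X$ and $e\gg0$, by Serre duality and Serre vanishing, applied to even and odd $e$ separately. Since $\dim X\geq3$ and $\CE$ is a vector bundle on all of $X$, this is the vanishing required in \texttt{Z1}. Finally $H^0(U,\CO_U)=k$ by normality.
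\end{proof}

\subsection{The ramified models do not descend}

\begin{lemma}\label{worst}
In case \textup{(R0)}, the variety $X$ contains a worst point.
\end{lemma}
\begin{proof}
Suppose that $U=X$. Let $\CD\simeq\CL^{-q}$ now denote the line subbundle of $\CE$ in \eqref{conj}.

We first check that $\CD$ is isotropic. At a closed point, let $D$ be the $\psi_0$-component of the Dieudonn\'e module, with its perfect hermitian form. By Steps 1 and 3 above, the fiber of $\CD$ is the image of $\Pi^{1-f}\Fr^f(D)$ in $D/\Pi D$. The operator $\Fr$ multiplies the hermitian form by $p$, up to $\sigma$. So the form on $\Pi^{1-f}\Fr^f(D)$ is divisible by $p$, as required.

Thus $\CL$ and $\CD$ are sections of a smooth quadric bundle of relative dimension $n-2$ over $X$. The locus $Z$ where they agree is locally defined by $n-2$ equations. So $Z$ is empty or has dimension at least one. The ample bundle $\CL^{q+1}$ is trivial on $Z$, and $Z$ is proper. Hence $Z$ is empty.

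Consequently the bundle $\CL^{-1}\otimes(\CE/\CD)$, of rank $n-1$, has a nowhere vanishing section, and its top Chern class is zero. The two monads show that $\CE$ and $\CE^{(q)}$ have the same class in $K_0(X)$. So $c_i(\CE)=q^ic_i(\CE)$, and the rational Chern classes of $\CE$ vanish in positive degrees. With $\lambda=c_1(\CL)$, the total Chern class of $\CL^{-1}\otimes(\CE/\CD)$ is therefore $(1-\lambda)^n/(1-(q+1)\lambda)$. Its term of degree $n-1$ is
\[
\frac{q^n-(-1)^n}{q+1}\,\lambda^{n-1}.
\]
This is nonzero because $\CL$ is ample, a contradiction.
\end{proof}

\begin{proposition}\label{nodescent}
In cases \textup{(R0)} and \textup{(R1)}, the formal completion of $\CX$ is not the base change of a formal deformation of $X$ over $W$.
\end{proposition}
\begin{proof}
Assume that it is.

In case (R1), the smooth projective variety $X$ then lifts to $W/p^2$. By Raynaud's theorem \cite[Corollaire 2.8]{DI87}, we have $H^j(X,\Omega_X^i\otimes\CB^{-1})=0$ for every ample line bundle $\CB$ whenever $i+j<\min(p,\dim X)$. But the map $\theta$ in \eqref{theta} extends over the finite set $X\setminus U$, and gives a nonzero section of $\Omega^1_X\otimes\CL^{-2}$. This is a contradiction.

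In case (R0), identify $\CO/\pi^2=\CO/p$ with $k[\varepsilon]$, where $\varepsilon=\pi$. The assumption implies that $\CX\otimes k[\varepsilon]$ is the trivial deformation of $X$. Choose a worst point, using Lemma \ref{worst}, and put
\[
B'=k[\varepsilon][[z_1,\dots,z_n]]\big/\bigl(\textstyle\sum_iz_i^2-2\varepsilon\bigr),\qquad B=B'/\varepsilon.
\]
By \eqref{cone}, the completed local ring of $\CX\otimes k[\varepsilon]$ at this point is $(B')^{\pm1}$. So $(B')^{\pm1}\simeq B^{\pm1}[\varepsilon]$ as deformations of $B^{\pm1}$.

Over the punctured spectrum of this ring, $B'$ and $B[\varepsilon]$ define \'etale double covers with the same reduction modulo $\varepsilon$. These covers are therefore isomorphic. Both rings have depth at least two, so taking global sections gives an isomorphism $B'\simeq B[\varepsilon]$ of $k[\varepsilon]$-algebras. Now $B[\varepsilon]$ has a $k[\varepsilon]$-algebra homomorphism to $k[\varepsilon]$. The ring $B'$ has none: each $z_i$ would map into $(\varepsilon)$, which would force $2\varepsilon=0$. This is a contradiction.
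\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{shim_zip}, Theorem \ref{vanishing} and Proposition \ref{embdim}, the functor $\Def_X$ is pro-represented by a ring $R$ with principal maximal ideal. The formal completion of $\CX$ is classified by a local homomorphism $R\to\CO$ of $W$-algebras. In particular $p$ is not nilpotent in $R$. So $R$ is a discrete valuation ring, and $R\to\CO$ is injective.

In case (U), this gives $R=W$. Otherwise $R$ is an integrally closed ring between $W$ and $W[\sqrt p]$, so it equals one of them. Proposition \ref{nodescent} excludes $W$. Hence $R\to\CO$ is an isomorphism.
\end{proof}

\subsection{The orthogonal models}\label{shim_orth}
Let $(V,Q)$ be the quadratic space in Theorem \ref{main_orth}, with self-dual lattice $\Lambda$ at $p$. The rational quadratic form $\tr_{F_0/\BQ}Q$ has exactly two negative directions. Let $G\subset\mathrm{GSpin}(\tr_{F_0/\BQ}Q)$ be the inverse image of $\mathrm{Res}_{F_0/\BQ}\mathrm{SO}(V)$. The Kuga--Satake construction gives a Shimura datum of Hodge type for $G$, and $\Lambda$ determines a hyperspecial subgroup.

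For small $K^p$, the model in Theorem \ref{main_orth} is Kisin's smooth model over $W$ \cite{Ki10}. It is proper by \cite[Corollary 4.1.7]{MP19}.

\begin{proof}[Proof of Theorem \ref{main_orth}]
The special fiber carries a $G$-zip whose type is the Hodge cocharacter \cite[Theorem 2.4.1]{Zh18}. Apply the representation $\Lambda/p\Lambda$. We obtain an orthogonal $F$-zip $\bigoplus_\psi\CE_\psi$ with an action of $\CO_{F_0}$. The Hodge filtration is trivial on $\CE_\psi$ for $\psi\neq\psi_0$. On $\CE=\CE_{\psi_0}$ it has the form $\CL\subset\CL^\perp\subset\CE$, with $\CL$ an isotropic line.

This gives \eqref{hodge} with $\CS=\CL^\perp/\CL$. The zip isomorphisms give \eqref{compose}, together with a monad $\CL^{-p}\to\CE_{\sigma\psi_0}\to\CL^p$ with cohomology $\CS^{(p)}$. So $U=X$ carries a $q$-zip of K3 type.

The completed local rings are the versal deformation rings with tensors of \cite[\S1.5 and Proposition 2.3.5]{Ki10}. Hence the connection identifies $T$ with the tangent bundle of the quadric of isotropic lines along $\CL$, which is $\CL^{-1}\otimes\CS$. This is \texttt{Z2}(a). Up to torsion, the Hodge line bundle of the Kuga--Satake abelian scheme is a positive power of $\CL$. So $\CL$ is ample, and \texttt{Z1} holds because $d\geq3$. We conclude as in case (U) of Theorem \ref{main}.
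\end{proof}

\section{Consequences}\label{app}

\subsection{Uniqueness of lifts}

\begin{proof}[Proof of Corollary \ref{cor_lift}]
The ring $A$ is canonically a $W$-algebra. Apply Theorem \ref{main} or Theorem \ref{main_orth} to the reductions of $\CY$ modulo the powers of the maximal ideal. We obtain a unique homomorphism $\CO\to A$, and isomorphisms between the reductions of $\CY$ and those of $\CX\otimes_\CO A$. These isomorphisms are unique by Proposition \ref{embdim}, hence compatible with one another. Both schemes are proper, so the resulting formal isomorphism algebraizes uniquely \cite[Th\'eor\`eme 5.4.1]{EGA3}.

For the last assertion, note that $W[\sqrt p]=W[x]/(x^2-p)$ and that $p$ is not a square in $W/p^2$.
\end{proof}

\subsection{Morphisms and correspondences}

\begin{proof}[Proof of Corollary \ref{cor_mostow}]
Let $g:X\to X'$ be finite \'etale. Since $\CX'$ is proper over a complete local ring, reduction is an equivalence between the finite \'etale covers of $\CX'$ and those of $X'$. Let $\CX''\to\CX'$ be the cover lifting $g$.

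The main theorems apply to both $\CX$ and $\CX''$, so the formal completions of both are universal deformations of $X$. By Corollary \ref{cor_lift}, there is a unique isomorphism of $W$-schemes $\CX\simeq\CX''$ which is the identity on $X$. Composing it with $\CX''\to\CX'$ gives a lift of $g$. Every finite \'etale lift of $g$ arises in this way, so the lift is unique.

This proves the first assertion, and (i) is a special case. For (ii), we may assume that the correspondence is connected. Lift one of its two maps, and apply the first assertion to the other. For (iii), base change the isomorphism in (i) to $\BC$ and lift it to the universal covers.
\end{proof}

\begin{remark}
In case (R1) with $n$ even, the twisted form $\theta$ that prevents lifting to $W/p^2$ is a contact form. Indeed, for a local generator $\ell$ of $\CL$ it is given by $b_0(\ell,\nabla\ell)$. Since $\nabla$ is integrable, $d\theta(\partial,\partial')=2b_0(\nabla_\partial\ell,\nabla_{\partial'}\ell)$. This pairing is nondegenerate on $\ker\theta=\Hom(\CL,\CL^\perp/\CL)$. The canonical bundle of $X$ is $\CL^n$ up to torsion. So $X$ is a smooth projective contact variety of dimension at least three with ample canonical bundle. By a theorem of Demailly \cite{De02}, no such variety exists over $\BC$.
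\end{remark}

\end{document}
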